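# Beyond the exponent 1/4 in the almost sure invariance principle by spectral methods

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gouëzel proved that a centered stationary $\mathbb R^d$-valued process in $L^p$, whose characteristic functions satisfy a decorrelation condition (H), can be coupled with a Brownian motion with error $o(n^\lambda)$ for every $\lambda>p/(4p-4)$. Under the same hypotheses we obtain every $\lambda>\max(1/p,1/5)$. Under the spectral gap assumption by which (H) is usually verified, we obtain every $\lambda>1/p$, which is the optimal threshold. For bounded processes with nondegenerate covariance the error is then polylogarithmic. We also show that the hypotheses of the nonstationary form of Gouëzel's theorem cannot give any exponent below $1/8$.

## 1. Results

Let $(A_\ell)_{\ell\ge0}$ be an $\mathbb R^d$-valued process, and put $S_I=\sum_{\ell\in I}A_\ell$. It satisfies the *almost sure invariance principle (ASIP) with exponent $\lambda$* if it can be coupled with i.i.d. centered Gaussian vectors $B_\ell$ so that
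$$\Delta_n:=\max_{k\le n}\Big|\sum_{\ell<k}(A_\ell-B_\ell)\Big|=o(n^\lambda)\quad\text{a.s.}$$
For complex random variables write $\operatorname{cov}(f,g)=\mathbb Efg-\mathbb Ef\,\mathbb Eg$. The hypotheses of Gouëzel [G] are the following.

**(H)** There are $\varepsilon_0,C,c>0$ with this property. Let $I_1,\dots,I_{r+s}$ be successive intervals, adjacent except for a gap of $k$ sites between $I_r$ and $I_{r+1}$. If all $|t_j|\le\varepsilon_0$, then
$$\Big|\operatorname{cov}\Big(e^{i\sum_{j\le r}t_j\cdot S_{I_j}},\,e^{i\sum_{j>r}t_j\cdot S_{I_j}}\Big)\Big|\le C\big(1+\max_j|I_j|\big)^{C(r+s)}e^{-ck}.$$

**(V)** $\sum_\ell|\mathbb EA_\ell|<\infty$, and there is a matrix $\Sigma$ with $|\operatorname{Cov}(S_I)-|I|\Sigma|\le C_\alpha|I|^\alpha$ for all intervals $I$ and all $\alpha>0$.

For a centered stationary process in $L^p$, $p>2$, (H) implies (V) [G, Lemma 2.7]. Every exponentially strongly mixing process satisfies (H).

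### Previous results

Under (H), (V) and an $L^p$ bound, Theorems 1.2 and 1.3 of [G] give every exponent $\lambda>p/(4p-4)$. This threshold always exceeds $1/4$. To my knowledge it has not been improved under these hypotheses or under a spectral gap assumption alone. The exponent $1/4+\epsilon$ still appears in current applications, for example [AS].

For independent vectors the optimal exponent is $1/p$ [KMT, E]. For real-valued sequences under mixing-type conditions, [MR1, DMR] obtain exponents down to $1/4$. The results I know that go below $1/4$ for dependent processes use an underlying independent or renewal structure. They cover:

- functions of i.i.d. sequences [BLW, KW];
- regenerative Markov chains [MR2, BV];
- real-valued Hölder observables of Young towers [K, CDKM].

### New results

**Theorem 1.** *Let $(A_\ell)$ be bounded in $L^p$, $p>2$, and satisfy (H) and (V). For every*
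$$\lambda>\max(1/p,\,1/5)$$
*there is a coupling with i.i.d. $N(0,\Sigma)$ vectors for which $\Delta_n=o(n^\lambda)$ a.s. and $\mathbb E\Delta_n=O(n^\lambda)$. In particular, this holds for every centered stationary process in $L^p$ satisfying (H).*

This improves [G] for every $p>2$. The threshold is optimal for $p\le5$, because an i.i.d. sequence satisfying the ASIP with exponent $\lambda$ has a moment of order $1/\lambda$, by Borel–Cantelli.

In applications, (H) is derived from the following spectral gap condition.

**(SG)** There are bounded operators $\mathcal L_t$, $|t|\le\varepsilon_0$, on a Banach space, a vector $u_0$ and a continuous functional $\xi_0$ with
$$\mathbb Ee^{i\sum_{\ell<k}t_\ell\cdot A_\ell}=\xi_0\mathcal L_{t_{k-1}}\cdots\mathcal L_{t_0}u_0 .$$
Moreover $\mathcal L_t=\mu_t\Pi_t+Q_t$, where $\Pi_t$ is a rank-one projection and $\Pi_tQ_t=Q_t\Pi_t=0$. Uniformly in $t$, one has $\|\Pi_t\|\le C$, $\|Q_t^k\|\le C\kappa^k$ with $\kappa<1$, and $|\xi_0\Pi_tu_0|\ge c>0$.

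This is what [G, §§2.2–2.3] establishes by classical or Keller–Liverani perturbation theory. For Markov chains the operators compose in the opposite order, and one takes adjoints.

Since characteristic functions are bounded by $1$ and equal $1$ at the origin, (SG) gives $|\mu_t|\le1$ and $\mu_0=\xi_0\Pi_0u_0=1$. So condition (I) of [G] holds. For a process bounded in $L^p$, Theorem 2.1 of [G] and its proof then give (H), the bound $|\operatorname{Cov}(S_I)-|I|\Sigma|\le C$, and exponential convergence of $\mathbb EA_\ell$ to a limit $\bar a$.

**Theorem 2.** *Let $(A_\ell)$ be bounded in $L^p$, $p>2$, and satisfy (SG).*

*(a) The conclusion of Theorem 1 holds for $(A_\ell-\bar a)$, for every $\lambda>1/p$.*

*(b) If the $A_\ell$ are uniformly bounded and $\Sigma$ is invertible, there is a coupling of $(A_\ell-\bar a)$ with $\Delta_n=O((\log n)^C)$ almost surely and in $L^1$.*

Theorem 2 applies to the $\mathbb R^d$-valued observables of [G, §2.2] for Anosov maps, multidimensional piecewise expanding maps, time-one maps of contact Anosov flows, and Gibbs–Markov maps.

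The $L^1$ bounds give the rate $n^{\lambda-1/2}$ in the functional central limit theorem, for the Wasserstein-1 distance associated with the supremum norm. Beating $n^{-1/4}$ in Wasserstein distance for dynamical systems is listed as open in [FW, §2.2]. Both theorems do so for $W_1$ when $p>4$.

The threshold $1/p$ is not attainable in the generality of Theorem 1.

**Theorem 3.** *There is a sequence of pairwise independent symmetric $\pm1$ variables that satisfies (H) and (V), but satisfies no ASIP with exponent $\lambda<1/8$.*

Thus the optimal threshold for bounded processes under (H) and (V) lies in $[1/8,1/5]$. I do not determine it. The example is not stationary.

### Method and credit

We use the dyadic coordinates of [KMT], but we do not construct quantile couplings. We bound a Wasserstein distance by duality, Gaussian interpolation, and the local expansion familiar from Stein's method. As in a paraproduct estimate, only the finest-scale derivative falls on the test function. This requires a two-sided decorrelation property (D), proved under (SG) in Section 4 and under (H) in Section 5.

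Band-limited noise and Cantor-like gaps come from [G], and coupling conditionally on the past comes from [BP]. Lemma 8 uses the characteristic function recursion of Tikhomirov and Heinrich [Ti, He].

## 2. Preliminaries

Until the end of Section 6, the process is bounded in $L^p$ and satisfies (H). Throughout, $n$ is large and $g=\lceil\log^2n\rceil$. A quantity is *negligible* if it is $O(n^{-K})$ for every $K$. We write $x\lesssim y$ for $x\le C(\log n)^Cy$.

We use the estimate
$$|\operatorname{Cov}(A_\ell,A_{\ell+k})|\le Ce^{-ck},\tag{1}$$
which is derived from (H) and the $L^p$ bound in [G, (2.12)]. In particular, sums over disjoint intervals have bounded covariance.

A *character of complexity $r$* is a variable $\exp(i\sum_\ell t(\ell)\cdot A_\ell)$, where $|t|\le\varepsilon_0$ and $t$ is a finitely supported step function with at most $r$ jumps. Suppose two such characters are supported in a common interval of length $4n$, on opposite sides of a gap of $k$ sites. Then (H) gives
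$$|\operatorname{cov}(\chi,\chi')|\le n^{Cr}e^{-ck}.\tag{2}$$

Fix a symmetric random vector $V$ whose characteristic function is supported in the unit ball, with $\mathbb P(|V|>x)\le Ce^{-c\sqrt x}$. For example, take independent coordinates with density proportional to $\prod_{k\ge1}(\sin(a_kx)/(a_kx))^2$, where $a_k=1/(4dk^2)$.

**Lemma 4.** *Let the process be centered, and put $A_I^*=\max_{\ell\in I}|A_\ell|$ and $b_I=1+\max_{J\subset I}\|S_J\|_2$, the maximum being over intervals. Fix $\epsilon>0$. Outside an event of negligible probability, every interval $I\subset[0,4n)$ satisfies $|S_I|\le n^\epsilon(b_I+A_I^*)$.*

*Proof.* Put $k=\lceil n^{\epsilon/3}\rceil$ and fix $r$. Split an interval $J\subset I$ into $k$ nearly equal pieces, and remove the first $g$ sites of each. This leaves possibly empty intervals $J_1,\dots,J_k$ of length at most $|J|/k$. Call $J_i$ large if $|S_{J_i}|>kb_I$.

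Let $\psi(x)$ be the average of $1-\cos(t\cdot x)$ over $|t|\le1$, so that $c1_{|x|\ge1}\le\psi(x)\le|x|^2$. Apply (2) to products of the variables $\psi(S_{J_i}/(kb_I))$. This shows that $r$ given pieces are all large with probability $O(k^{-2r})$.

Hence, outside probability $O(n^4k^{-r})$, no pair $(I,J)$ has $r$ large pieces. Then
$$|S_J|\le kgA_I^*+k^2b_I+r\max_i|S_{J_i}|.$$
Iterating $O(1/\epsilon)$ times gives $|S_I|\le C_{r,\epsilon}k^2(b_I+A_I^*)$. Since $r$ is arbitrary, the lemma follows. ∎

By Hölder's inequality and the $L^p$ bound, the exceptional event contributes negligibly to first and second moments of these sums.

### Windows and Haar coefficients

Fix a nondecreasing sequence of powers of two $L(m)$ with $m^2\le L(m)\le2^{m-1}$ for $m\ge m_0$, where $m_0$ is large. Cut $\mathbb N$ into successive intervals: for $m=m_0,m_0+1,\dots$, a *spacer* of length $L(m)$ followed by *window $m$*, of length $2^m$. Cut window $m$ into *blocks* of length $L(m)$. Let $X_j$ be the sum of the $A_\ell$ over block $j$.

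When $m$ is fixed, write
$$n=2^m,\qquad L=L(m),\qquad N=n/L.$$
The windows up to $m$ lie in $[0,4n)$.

Each window has the following *nodes* $v$, each with a set of blocks $I_v$ and a function $h_v$ supported on $I_v$.

- One node has $I_v$ equal to the whole window and $h_v=1$ there.
- Each dyadic interval $I_v$ of at least two blocks gives a node, with $h_v=1$ on its left half and $h_v=-1$ on its right half.

The $h_v$ form an orthogonal basis, and $\sum_jh_v(j)^2=|I_v|$ is the number of blocks in $I_v$. Put $\mathcal H_vx=\sum_jh_v(j)x_j$.

A block of window $m$ belongs to at most $m+1$ sets $I_v$. Expanding the indicator of an initial segment in this basis gives, within that window,
$$\max_k\Big|\sum_{j\le k}x_j\Big|\le(m+1)\max_v|\mathcal H_vx|.\tag{3}$$

### The property (D)

Put $\rho(m)=2(m+1)/\varepsilon_0$, and choose periods $P(m)\in[4^m,8^m]$. A subscript $j$ or $v$ on $L,\rho,P$ denotes the value in the corresponding window. With independent standard Gaussian vectors $Z_v$ and independent copies $V_v$ of $V$, define
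$$O_v(x)=\mathcal H_vx+\sqrt{L_v}\,Z_v+\rho_vV_v\pmod{P_v\mathbb Z^d}.$$

Let $\Psi$ be a measurable function of the $O_v$ in windows $m_0,\dots,m$, with $|\Psi|\le1$. Then $\Phi(x)=\mathbb E\Psi(O(x))$ is a trigonometric polynomial:
$$\Phi(x)=\sum_\omega c_\omega e^{i\sum_v\omega_v\cdot\mathcal H_vx},\qquad \omega_v\in\tfrac{2\pi}{P_v}\mathbb Z^d,\quad|\omega_v|\le\rho_v^{-1},\quad|c_\omega|\le1.\tag{4}$$
Its frequencies in each $x_j$ have norm at most $\varepsilon_0/2$.

Let $J$ consist of at most three consecutive blocks of window $m$. Let $J^+$ be $J$ together with the adjacent block or spacer on each side. Let $X^J$ be $X$ with the entries in $J^+$ set to zero.

**(D)** Uniformly in the periods, $\Psi$, $J$ and $|\tau_j|\le\varepsilon_0$, the quantity $\operatorname{cov}\big(e^{i\sum_{j\in J}\tau_j\cdot X_j},\Phi(X^J)\big)$ is negligible.

Adding deterministic vectors to the $A_\ell$ does not affect (D).

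## 3. From (D) to a coupling

**Proposition 5.** *Let the process be centered and satisfy (D). Suppose that $|\operatorname{Cov}(S_I)-|I|\mathrm{Id}|\le CL(m)$ for all intervals $I$ in window $m$. Let $M=M(m)\ge\sqrt{L(m)}$. Then, on an extension of the probability space, there are independent $G_j\sim N(0,L_j\mathrm{Id})$ such that, for every $m$,*
$$\mathbb E\max_v|\mathcal H_v(X-G)|\lesssim\delta_m:=\frac{M^3}{L}+\frac1M\sum_j\mathbb E\big[|X_j|^21_{|X_j|>M}\big].$$

Here and in the proof, nodes and blocks range over window $m$. Note that $\delta_m\ge M$.

*Proof.* **Step 1: duality.** Take $P(m')=4^{m'}$ for all $m'$. Let $\mathcal P$ be the collection of observations $O_v(X)$ from earlier windows. Put $\|y\|=\max_v|y_v|$, and let $G'$ be an independent Gaussian vector with the law required of $G$.

We shall prove
$$|\mathbb E\Psi(\mathcal P,\mathcal HX)-\mathbb E\Psi(\mathcal P,\mathcal HG')|\lesssim\delta_m\tag{5}$$
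for all bounded measurable $\Psi(\mathcal P,y)$ that are $n^2$-periodic and $1$-Lipschitz in $y$.

This implies the proposition, as follows. The noise in $O(X)$ has expected norm $\lesssim\sqrt L$, so (5) also holds with $O(X)$ in place of $\mathcal HX$. Apply Kantorovich duality on the torus conditionally on $\mathcal P$, with a measurable choice of optimal couplings [Vi, Chapter 5]. Using $\mathcal P$, the current observations and fresh randomness, we obtain a vector $G$ that has the required law and is independent of $\mathcal P$. The expected torus distance between $\mathcal HG$ and $\mathcal HX$ is $\lesssim\delta_m$.

The norm $\|y\|$ exceeds the torus norm by at most $2\|y\|^2/n^2$, and $\mathbb E\|\mathcal H(X-G)\|^2\le Cn^2$. This gives the stated bound. The Gaussian vectors of earlier windows are functions of $\mathcal P$ and their own auxiliary randomness, so they are independent of the new one.

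**Step 2: interpolation.** We suppress $\mathcal P$ from the notation. Almost everywhere, $\sum_v|\nabla_v\Psi|\le1$. For $a\in[1/n,1]$, put
$$\sigma=M\log^2n,\qquad s_v^2=\sigma^2+(1-a^2)L|I_v|,$$
$$u(y)=\mathbb E_Z\Psi\big(y+(s_vZ_v)_v\big),\qquad f(a)=\mathbb E\,u\big(a(\mathcal HX+\rho V)\big).$$
Here $u$ depends on $a$. The values $f(1)$ and $f(1/n)$ differ by $\lesssim M$ from the two expectations in (5). So it suffices to bound $\int|f'|$.

Put $\partial_j=\sum_vh_v(j)\nabla_v$ and $U_j(x)=\mathbb E_V(\partial_ju)(a(\mathcal Hx+\rho V))$. Define $U_{ji}$ and $U_{jik}$ in the same way from $\partial_j\partial_iu$ and $\partial_j\partial_i\partial_ku$. Thus $\partial U_j/\partial x_i=aU_{ji}$. The heat equation and the orthogonality of the $h_v$ give
$$f'(a)=\sum_j\mathbb E[X_j\cdot U_j(X)]-aL\sum_j\mathbb E\operatorname{tr}U_{jj}(X)+O(\rho\,\mathbb E\|V\|).\tag{6}$$
The last term is $\lesssim1$.

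**Step 3: derivatives.** We have $u(y+\eta)=\mathbb E_Z[\Psi(y+sZ)\Lambda(\eta)]$, where
$$\Lambda(\eta)=\exp\sum_v\Big(\frac{\eta_v\cdot Z_v}{s_v}-\frac{|\eta_v|^2}{2s_v^2}\Big).$$
The same formula holds with $\nabla_vu,\nabla_v\Psi$ in place of $u,\Psi$. Differentiating it in $\eta$ gives, whenever $\sum_v|\eta_v|\le CM\log n$,
$$|\nabla_v\nabla_{v'}u(y)|\le\frac{\mathbb E_Z[|\nabla_v\Psi|\,\|Z\|]}{\sigma},\qquad|\nabla_v\nabla_{v'}\nabla_{v''}u(y+\eta)|\le\frac{\mathbb E_Z[|\nabla_v\Psi|\,\Theta]}{s_{v'}s_{v''}}.\tag{7}$$
Here $\Theta=C(1+\|Z\|)^2e^{C\|Z\|/\log n}$ satisfies $\mathbb E\Theta\lesssim1$. The gradient of $\Psi$ is evaluated at $y+sZ$, which does not depend on $\eta$. The first bound gives $|U_{ji}|\le C/M$.

Let $\Omega_j(x)$ be the supremum of $|U_{jik}(x+x')|$ over $|i-j|,|k-j|\le2$ and over all $x'$ supported within distance $2$ of $j$, with entries of norm at most $M$. We claim that, for every $x$,
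$$\sum_j\Omega_j(x)\lesssim\max_v\frac{|I_v|}{s_v^2}\le\frac1{L(1-a^2+1/N)}.\tag{8}$$
Expand $\partial_j\partial_i\partial_k$ into $O(\log^3n)$ triples of nodes. In each triple, let $v$ be a node with the smallest $|I_v|$. Apply (7) with $\eta=a\mathcal Hx'$, using $s_{v'}s_{v''}\ge s_v^2$. A given $v$ occurs for at most $5|I_v|$ values of $j$. The claim now follows from $\sum_v|\nabla_v\Psi|\le1$.

**Step 4: local expansion.** Put $C_{ji}=\mathbb EX_jX_i^T$. Write $\dot X=X^{\{j\}}$ and $\ddot X=X^J$, where $J$ consists of the blocks $i$ of the window with $|i-j|\le1$.

From $s_vZ_v$ we can split off an independent component $a\sqrt LZ'_v$, leaving variance at least $\sigma^2/2$. After averaging over the noise in $\mathcal P$, the entries of $U_j$ and $U_{ji}$ are therefore functions $\Phi$ of the type in (D), up to a bounded factor. The period in window $m$ is $n^2/a\in[4^m,8^m]$.

Since $p>2$, a coordinate $x$ of a block sum is approximated in $L^2$ by $(e^{ihx}-1)/(ih)$ to any polynomial accuracy, with $h$ a negative power of $n$. Hence (D) shows that
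$$\mathbb E[X_j\cdot U_j(\dot X)]\quad\text{and}\quad\mathbb E\langle X_jX_i^T-C_{ji},U_{ji}(\ddot X)\rangle\quad(i\in J)$$
are negligible. Also,
$$X_j\cdot\big(U_j(X)-U_j(\dot X)\big)=a\sum_{i\in J}\int_0^1\big\langle X_jX_i^T,U_{ji}(\dot X+\theta(X-\dot X))\big\rangle\,d\theta.$$

In the expectation of the right side, make three replacements. First replace the argument of $U_{ji}$ by $\ddot X$. Next replace $X_jX_i^T$ by $C_{ji}$, at negligible cost. Finally replace $\ddot X$ by $X$.

Put $Y_j=\max_{|i-j|\le2}|X_i|$, and note that $|C_{ji}|\le CM^2$. The first and third replacements cost at most $CM^3\Omega_j(X)$ if $Y_j\le M$, and at most $CY_j^2/M$ otherwise. By (8),
$$\Big|\sum_j\mathbb E[X_j\cdot U_j(X)]-a\sum_{|i-j|\le1}\mathbb E\langle C_{ji},U_{ji}(X)\rangle\Big|\lesssim\frac{M^3}{L(1-a^2+1/N)}+\delta_m.\tag{9}$$

**Step 5: covariances.** What remains of (6) is $a\sum_{v,v'}\mathbb E\langle\Gamma_{vv'},\nabla_v\nabla_{v'}u\rangle$, where
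$$\Gamma_{vv'}=\sum_{|i-j|\le1}h_v(j)h_{v'}(i)\,(C_{ji}-L1_{i=j}\mathrm{Id}).$$
By (1), dropping the restriction $|i-j|\le1$ changes this negligibly. Both $h_v$ and $h_{v'}$ are constant on the pieces of a partition into boundedly many intervals. The covariance hypothesis and (1) therefore give $|\Gamma_{vv'}|\le CL$.

Moreover, $\Gamma_{vv'}=0$ unless $I_v$ and $I_{v'}$ meet or are adjacent. Each $v$ has $O(\log n)$ such partners with $|I_{v'}|\ge|I_v|$. By the first bound in (7), the remaining sum is $\lesssim L/\sigma\le M$.

Integrating (6) and (9) over $a$ proves (5). ∎

## 4. Property (D) under a spectral gap

**Proposition 6.** *(SG) implies (D), for every sequence $L(m)$ as in Section 2.*

*Proof.* Let $\Lambda_j$ be the set of $t\in(2\pi/P_j)\mathbb Z^d$ with $|t|\le\varepsilon_0$. Treat the spacers, including the one after window $m$, as blocks with $\Lambda_j=\{0\}$. Number the blocks to the left of $J^+$ by $1,\dots,k$, and those to its right by $l,\dots,z$.

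For a function $\theta$ on the product of these $\Lambda_j$, let $\|\theta\|_*$ be the infimum of the total variations of complex measures whose Fourier transform equals $\theta$ there. We use three facts.

- The norm $\|\cdot\|_*$ is submultiplicative.
- Characteristic functions have norm at most $1$.
- A function of $(t_j)_{j\in B}$ has norm at most $\sup|\theta|\prod_{j\in B}|\Lambda_j|$, by Fourier inversion on the torus.

Put $\chi=e^{i\sum_J\tau_j\cdot X_j}$ and $\theta(t)=\operatorname{cov}(\chi,e^{it\cdot X^J})$. By (4) and $|\Phi|\le1$, it suffices to show that $\|\theta\|_*$ is negligible.

Put $T_j=\mathcal L_{t_j}^{L_j}$. Let $T_J$ be the corresponding product over $J$ with parameters $\tau_j$, and let $L',L''\ge L$ be the lengths of the two neighbors of $J$. Then
$$\theta(t)=\xi_0T_z\cdots T_l\,W\,T_k\cdots T_1u_0,\qquad W=\mathcal L_0^{L''}T_J\mathcal L_0^{L'}-(\mathbb E\chi)\mathcal L_0^{L'+|J|L+L''}.$$
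We have $\Pi_0T_J\Pi_0=\alpha\Pi_0$ for a bounded scalar $\alpha$, and $\mathbb E\chi=\alpha+O(\kappa^L)$. Thus $\|W\|\le C\kappa^L$.

Put $c_t=\xi_0\Pi_tu_0$, $e_j=\Pi_{t_j}u_0/c_{t_j}$ and $e'_j=\xi_0\Pi_{t_j}/c_{t_j}$. Since $\Pi_{t_j}$ has rank one, $e_j\xi_0\Pi_{t_j}=\Pi_{t_j}=\Pi_{t_j}u_0e'_j$. Consequently
$$T_j=e_j\xi_0T_j+R_j=T_ju_0e'_j+R'_j,\qquad\|R_j\|,\|R'_j\|\le C\kappa^{L_j}.$$
Iterating these identities gives
$$T_k\cdots T_1u_0=\sum_{a=0}^k\phi_a\,R_k\cdots R_{a+1}e_a,\qquad\xi_0T_z\cdots T_l=\sum_{b=l}^{z+1}\phi'_b\,e'_bR'_{b-1}\cdots R'_l.$$
Here $e_0=u_0$, $e'_{z+1}=\xi_0$, $\phi_a=\xi_0T_a\cdots T_1u_0$ and $\phi'_b=\xi_0T_z\cdots T_bu_0$.

The factors $\phi_a$ and $\phi'_b$ are characteristic functions, so their norms are at most $1$, however many variables they involve. The remaining factor,
$$e'_bR'_{b-1}\cdots R'_l\,W\,R_k\cdots R_{a+1}e_a,$$
depends only on the $t_j$ with $a\le j\le b$.

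In window $m'$ we have $|\Lambda_j|\le C8^{dm'}$ and $L_j\ge m'^2$. For $m_0$ large, this gives $|\Lambda_j|\max(\|R_j\|,\|R'_j\|)\le1/2$. Therefore
$$\|\theta\|_*\le n^C\kappa^L\sum_{a,b}2^{-(k-a)-(b-l)},$$
which is negligible. ∎

## 5. Property (D) under (H)

In this section the process is centered and satisfies (V) with $\Sigma=\mathrm{Id}$.

**Proposition 7.** *Let $L(m)=2^{\lceil\beta m\rceil}$. Then (D) holds if $1/2<\beta<1$. It also holds if $2/5<\beta<1/2$ and $p\ge4$.*

We need an estimate for a single block. Related one-dimensional estimates under other mixing conditions appear in [HL].

**Lemma 8.** *If $p\ge4$, then for every $\epsilon>0$ and every interval $I$, the quadratic Wasserstein distance satisfies $W_2(S_I,N(0,|I|\mathrm{Id}))\le C_\epsilon|I|^\epsilon$.*

*Proof.* In this proof put $n=|I|$, and assume $n$ large and $\epsilon$ small. Split $I$ into intervals with lengths in $[g,2g]$ and sums $x_1,\dots,x_k$. For $|t|\le n^{-\epsilon}$, put
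$$z_j=e^{it\cdot x_j}-1,\qquad\phi_j=\mathbb E\prod_{i\le j}(1+z_i),\qquad c_{j,s}=\mathbb Ez_j\cdots z_{j-s+1},$$
with $z_j=0$ for $j\le0$. Let $\gamma=Cg\max(|t|,n^{-1/2})$, so that $\|t\cdot x_j\|_4\le\gamma$. Fix a large integer $K$.

Apply Cauchy–Schwarz to the even and odd indices, and then (2). This gives $\mathbb E|z_j\cdots z_{j-s+1}|\le2\gamma^s$ for $s\le K$. Centering gives $|c_{j,1}|\le\gamma^2$.

Expand the product defining $\phi_j$ from its last factor, stopping at the first term $1$. That term leaves a gap of at least $g$ sites, so (2) gives
$$\phi_j=\phi_{j-1}+\sum_{s=1}^{K-1}c_{j,s}\phi_{j-s-1}+O(\gamma^K).$$
Define $u_j=0$ for $j\le0$, and $u_j=\sum_{s=1}^{K-1}c_{j,s}\prod_{i=1}^s(1+u_{j-i})^{-1}$ for $j\ge1$. By induction $u_j=O(\gamma^2)$, and hence $u_j=c_{j,1}+c_{j,2}+c_{j,3}+O(\gamma^4)$.

The errors $r_j=\phi_j-(1+u_j)\phi_{j-1}$ satisfy $|r_j|\le C\gamma^K+C\gamma^2\max_{i<j}|r_i|$. So $r_j=O(\gamma^K)$. By Taylor's formula,
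$$u_j=-\tfrac12\mathbb E(t\cdot x_j)^2-\mathbb E(t\cdot x_j)(t\cdot x_{j-1})+iq_j(t)+O(\gamma^4),$$
where $q_j$ is a real homogeneous cubic with coefficients $O(g^3)$. By (V) and (1), $|1+u_j|\le\exp(-g|t|^2/4+Cg^4n^{-2})$. Taking $K$ large, we obtain
$$\phi_k=\prod_j(1+u_j)+O(n^{-d-1}),\qquad\Big|\prod_j(1+u_j)\Big|\le Ce^{-n|t|^2/8}.$$

Let $f$ be the density of $(S_I+n^\epsilon V)/\sqrt n$. Its Fourier transform vanishes for $|s|>n^{1/2-\epsilon}$ and is $O(n^{-d-1})$ for $|s|>\log n$. For $|s|\le\log n$, summing $\log(1+u_j)$ gives
$$\hat f(s)=e^{-|s|^2/2}(1+iq(s))+O(n^{-1+3\epsilon}),$$
with $q$ a real homogeneous cubic with coefficients $\lesssim n^{-1/2}$.

Let $\varphi$ be the standard Gaussian density. By Fourier inversion, $\|f-\varphi(1+Q)\|_\infty=O(n^{-1+4\epsilon})$, where $Q$ is an odd cubic polynomial with coefficients $\lesssim n^{-1/2}$.

The function $f_0=\varphi(1+Q1_{|x|\le\log n})$ is a probability density with second moment $d$. The second moment of $f$ is $d+O(n^{-1+2\epsilon})$. On $|x|\le\log n$ we have $\int|x|^2|f-f_0|=O(n^{-1+5\epsilon})$. Comparing second moments gives the same bound on the complement. Therefore
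$$W_2(f,f_0)^2\le2\int|x|^2|f-f_0|=O(n^{-1+5\epsilon}).$$
Talagrand's inequality [Ta] gives
$$W_2(f_0,\varphi)^2\le2\int f_0\log(f_0/\varphi)\le2\int Q^2\varphi\lesssim1/n.$$
Rescaling and removing the noise proves the lemma with $3\epsilon$ in place of $\epsilon$. ∎

*Proof of Proposition 7.* Nodes and blocks now range over all windows up to $m$. There are $O(N)$ of each.

Call a random variable *$r$-simple* if it is a linear combination of characters of complexity $O(r)$, supported in $[0,4n)$ outside $J^+$, whose coefficients have total modulus $n^{O(r)}$. Apply (2) on both sides of $J$. This shows that an $r$-simple variable has covariance at most $n^{Cr}e^{-cL}$ with $e^{i\sum_J\tau_j\cdot X_j}$.

It therefore suffices to approximate $\Phi(X^J)$ in $L^1$, with negligible error, by an $r$-simple variable with $r\le n^{-\delta}L$ for some $\delta>0$. By (4), $\Phi(X^J)$ is itself $N$-simple. This settles the case $\beta>1/2$.

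Now let $2/5<\beta<1/2$. Choose $\delta>0$ with $1-3\beta/2+3\delta<\beta$, and put
$$D_0=n^\delta N/L,\qquad D=n^\delta D_0,\qquad w=\sqrt{ND}.$$
Then $D\le w\le n^{-2\delta}L$.

We first approximate $\Phi$ under a Gaussian law, with error exponentially small in $D$. We then transfer the approximation to $X$ at a cost $e^{o(D)}$.

**Step 1: approximation under a Gaussian law.** Let $\mathcal K$ be convolution with $\bigotimes_vN(0,\frac12L_v\mathrm{Id})$. Put $\Psi_0(y)=\mathbb E\Psi(y+\rho V)$ and $\Psi_1=\mathcal K\Psi_0$, so that $\Phi(x)=\mathcal K\Psi_1(\mathcal Hx)$.

Let $\nu=\bigotimes_v\nu_v$, with $\nu_v=N(0,L_v(|I_v|+\frac12)\mathrm{Id})$, and let $E_v$ denote integration against $\nu_v$. Write the Hoeffding decomposition
$$\Psi_1=\sum_T\Psi_T,\qquad\Psi_T=\prod_{v\in T}(1-E_v)\prod_{v\notin T}E_v\,\Psi_1.$$
Give a set $T$ of nodes the weight $\pi(T)=\sum_{v\in T}|I_v|^{-1}$. Let $\Psi_{\rm lo}$ be the sum of the terms with $\pi(T)\le D$. Put $R=\Psi_1-\Psi_{\rm lo}$ and $\Phi_{\rm lo}(x)=\mathcal K\Psi_{\rm lo}(\mathcal Hx)$.

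There are at most $CN/b$ nodes with $|I_v|>b$. Taking $b=\sqrt{N/D}$ shows that $\pi(T)\le D$ implies $|T|\le Db+CN/b\le Cw$. Each $\Psi_T$ is a trigonometric polynomial in $y_T$, bounded by $2^{|T|}$, with frequencies as in (4). Hence $\Phi_{\rm lo}(X^J)$ is $w$-simple, with frequencies of norm at most $\varepsilon_0/2$.

In coordinate $v$, the convolution maps $L^2(N(0,L_v(|I_v|+1)\mathrm{Id}))$ to $L^2(\nu_v)$ and preserves means. By the Hermite expansion, its squared norm on centered functions is
$$\frac{|I_v|+1/2}{|I_v|+1}\le e^{-1/(4|I_v|)}.$$
By tensorization, if $|F|\le1$, the components of $\mathcal KF$ of weight greater than $x$ have total $L^2(\nu)$ norm at most $e^{-x/8}$.

Fix the coordinates $y_B$ in a set $B$ of nodes, and sort the terms of $R$ according to $T\cap B$. Applying the preceding bound in the other coordinates gives
$$\|R(y_B,\cdot)\|_{L^2(\nu)}\le\sum_{T_1\subset B}2^{|T_1|}e^{-(D-|B|)/8}\le4^{|B|}e^{-D/8}.$$
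The function $R$ has at most $n^C$ frequencies in each variable. So $\sup_{y_B}|R|^2$ is at most $n^{C|B|}$ times the average of $|R|^2$ over $y_B$ in the torus. For $k\ge1$, the function $R_k=\max_{|B|\le k}\sup_{y_B}|R|$ therefore satisfies
$$\int R_k^2\,d\nu\le n^{Ck}e^{-D/4}.\tag{10}$$

Write $[x]$ for the representative of $x$ in $[-P/2,P/2)^d$, with the relevant period $P$. Define
$$\operatorname{cost}(e)=\sum_v\min\big(|[e_v]|^2/L_v,\,1\big).$$
If $\operatorname{cost}(e)\le k$, then
$$|\mathcal KR(y+e)|\le e^k\big(\mathcal K(R_k^2)(y)\big)^{1/2}.\tag{11}$$
Indeed, $R_k$ absorbs the at most $k$ coordinates with $|[e_v]|^2>L_v$. In the other coordinates, remove the shift by the Gaussian change of density and apply Cauchy–Schwarz.

**Step 2: an auxiliary coupling.** Number the blocks $1,2,\dots$ from left to right. Let $g_j$ be $g$ times the largest power of two dividing $j$. Since $\sum_{j\le x}g_j\le gx\log_2(2x)$ and $\beta<1/2$, summing over windows gives
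$$\sum_jg_j/L_j\lesssim N/L.\tag{12}$$

Whenever $g_i>L_i/2$, discard all blocks meeting the $g_i$ sites that start at the beginning of block $i$. This discards at most $3g_i/L_i$ blocks. Also discard the blocks in $J^+$. By (12), at most $D_0$ blocks are discarded.

For each retained block write $X_j=X_j^1+X_j^2$, where $X_j^2$ is the sum over its first $g_j$ sites. For every $i$, a gap of at least $g_i$ sites separates $(X_j^1)_{j<i}$ from $(X_j^1)_{j\ge i}$. Likewise, such a gap separates $(X_j^2)_{j\le i}$ from $(X_j^2)_{j>i}$.

For $s=1,2$, let $Y_j^s=X_j^s+(2/\varepsilon_0)V_j^s$, with fresh copies of $V$. Let $\tilde Y_j^s$ be independent variables whose laws are mixtures: weight $1-n^{-10}$ on the law of $Y_j^s$, and weight $n^{-10}$ on the uniform law on $[-P_j/2,P_j/2)^d$. We claim that, for each $s$,
$$\operatorname{Law}\big((Y_j^s\bmod P_j)_j\big)\le2\operatorname{Law}\big((\tilde Y_j^s\bmod P_j)_j\big).\tag{13}$$

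Use index intervals $[b2^i,(b+1)2^i)$ for $s=1$, and $(b2^i,(b+1)2^i]$ for $s=2$. Take densities with respect to the uniform probability on the torus. By (2) and Fourier inversion, the joint density on such an interval differs from the product of the densities on its halves by at most
$$n^{C2^i}e^{-cg2^{i-1}}\le n^{-12\cdot2^i}.$$
The corresponding product density of the $\tilde Y_j^s$ is at least $n^{-10\cdot2^i}$. So the largest density ratio $a_i$ at level $i$ satisfies $a_0\le1+n^{-4}$ and $a_i\le a_{i-1}^2+n^{-4}$. Thus $a_i\le\exp((2^{i+1}-1)n^{-4})$, which proves (13).

Couple $\tilde Y_j^1$ optimally in $W_2$ with $\tilde G_j\sim N(0,L_j\mathrm{Id})$, independently over $j$. On the original space, draw $G_j$ from the conditional law of $\tilde G_j$ given $\tilde Y_j^1\equiv Y_j^1\pmod{P_j}$, using independent randomness for each $j$. For discarded blocks take independent Gaussian $G_j$. By (13),
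$$\operatorname{Law}(G)\le2\bigotimes_jN(0,L_j\mathrm{Id}).\tag{14}$$

On retained blocks $X_j=G_j+\zeta_j^1+\zeta_j^2+\zeta_j^3$, where
$$\zeta_j^1=Y_j^1-G_j,\qquad\zeta_j^2=Y_j^2,\qquad\zeta_j^3=-(2/\varepsilon_0)(V_j^1+V_j^2).$$
For each $s$, the law of $(\zeta_j^s\bmod P_j)_j$ is at most twice that of $(\tilde\zeta_j\bmod P_j)_j$, for some independent centered vectors $\tilde\zeta_j$ with
$$\sum_j\mathbb E|\tilde\zeta_j|^2/L_j\le D_0.\tag{15}$$
This follows from (12), (13), Lemma 8 and $\mathbb E|X_j^2|^2\le Cg_j$.

**Step 3: the cost of the coupling.** Put $\theta=\log^3n$. Call $(j,s)$ a *defect* if $|[\zeta_j^s]|>\sqrt{L_j}/\theta$, and let $\mathcal N_s$ count the defects of type $s$. Put $\bar\zeta_j^s=[\zeta_j^s]$, except at defects and discarded blocks, where $\bar\zeta_j^s=0$.

By (15) and Chebyshev's inequality, $\mathbb Ez^{\mathcal N_s}\le2e^{z\theta^2D_0}$ for $z\ge1$. Thus $\mathcal N=\mathcal N_1+\mathcal N_2$ satisfies
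$$\mathbb E5^{\mathcal N}\le2e^{25\theta^2D_0}.\tag{16}$$
Defects of type 3 are independent. If $L_j\ge\log^{20}n$, such a defect has probability at most $e^{-\log^3n}$, by the tail bound on $V$. There are $\lesssim1$ other blocks. So, for every fixed $C$,
$$\log\mathbb E\exp(C\mathcal N_3\log^2n)\lesssim1.\tag{17}$$

We next show that, for every fixed $C$ and each $s$,
$$\mathbb E\,n^{C\operatorname{cost}(\mathcal H\bar\zeta^s)}\le2e^{O(\theta^2D_0)}.\tag{18}$$
At the price of the factor $2$, replace $\zeta^s$ by $\tilde\zeta$. Let $y$ be a coordinate of $\mathcal H_v\bar\zeta/\sqrt{L_v}$, and put $d_v=\sum_{j\in I_v}\mathbb E|\tilde\zeta_j|^2/L_j$. Then $y$ is a sum of independent terms bounded by $1/\theta$, with total variance at most $d_v$. Since the $\tilde\zeta_j$ are centered, $|\mathbb Ey|\le2\theta d_v$.

The function $\min(x^2,1)$ is $2$-Lipschitz, and $e^{\theta\min(x^2,1)}\le\cosh(3\theta x)$. Hence
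$$\mathbb Ee^{\theta\min(y^2,1)}\le e^{4\theta^2d_v}\,\mathbb E\cosh\big(3\theta(y-\mathbb Ey)\big)\le e^{C\theta^2d_v}.$$
The pairs (node, coordinate) split into $O(\log n)$ classes, each with disjoint sets $I_v$. Use independence within a class and Hölder's inequality across classes. Since $\theta/\log^2n\to\infty$, this gives (18).

Put $k_0=D/\log^3n$ and $e=\mathcal H(X^J-G)$. Each defect or discarded block affects $O(\log n)$ nodes. On $\{\mathcal N\le k_0\}$ we therefore have
$$\operatorname{cost}(e)\le3\sum_{s=1}^3\operatorname{cost}(\mathcal H\bar\zeta^s)+C(k_0+\mathcal N_3+D_0)\log n.$$
By (17), (18) and Hölder's inequality, $\mathbb E[n^{C\operatorname{cost}(e)}1_{\mathcal N\le k_0}]\le e^{o(D)}$ for every fixed $C$. Combining this with (10), (11), (14) and Cauchy–Schwarz gives
$$\begin{aligned}\mathbb E\big[|\mathcal KR(\mathcal HX^J)|1_{\mathcal N\le k_0}\big]&\le e^{-D/8}\sum_{k\ge1}n^{Ck}\,\mathbb P\big(\mathcal N\le k_0,\ \operatorname{cost}(e)\ge k-1\big)^{1/2}\\&\le e^{-D/8+o(D)}.\end{aligned}\tag{19}$$

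**Step 4: removing the cutoff.** For integers $x\ge0$, Newton's formula gives $1_{x\le k_0}=\sum_ic_i\binom xi$ with $|c_i|\le2^i$. Let $q(x)$ be the sum over $i\le r:=\lceil w\log^2n\rceil$. Then $|q(x)-1_{x\le k_0}|\le2^{-r}5^x$.

With $\Phi$ and $\Phi_{\rm lo}$ evaluated at $X^J$,
$$\Phi-\Phi_{\rm lo}\,q(\mathcal N)=\Phi1_{\mathcal N>k_0}+\mathcal KR(\mathcal HX^J)1_{\mathcal N\le k_0}+\Phi_{\rm lo}\big(1_{\mathcal N\le k_0}-q(\mathcal N)\big).$$
All three terms are negligible in $L^1$, by (16), (19) and $|\Phi_{\rm lo}|\le n^{Cw}$. Hence $\Phi(X^J)$ is negligibly close in $L^1$ to
$$F=\Phi_{\rm lo}(X^J)\,\mathbb E[q(\mathcal N)\mid(A_\ell)].$$

The variable $\binom{\mathcal N}{i}$ is a sum of products of $i$ distinct defect indicators. Given $(A_\ell)$, these indicators are independent. Each conditional probability is a trigonometric polynomial in $X_j^1$ or $X_j^2$, with at most $n^C$ terms, coefficients bounded by $1$, and frequencies of norm at most $\varepsilon_0/2$. So $F$ is $r$-simple. Since $r\le n^{-\delta}L$, the proof is complete. ∎

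## 6. Proofs of Theorems 1 and 2

Subtract the means $\mathbb EA_\ell$. This changes the partial sums under study by $O(1)$.

For the projection of the process on $\ker\Sigma$, (V) gives $b_I\le C_\epsilon n^\epsilon$. Also $\mathbb EA^*_{[0,4n)}\le Cn^{1/p}$. By Lemma 4, the partial sums of this projection up to time $n$ have expected maximum $O(n^{1/p+2\epsilon})$. It remains to treat the projection on the range of $\Sigma$. Linear maps preserve our hypotheses, so we may assume $\Sigma=\mathrm{Id}$.

**Theorems 1 and 2(a).** Choose $\beta$ with $2/p<\beta<\min(2\lambda,1)$. For Theorem 1, require also that $\beta>2/5$ and $\beta\ne1/2$. If $\beta<1/2$, then $p>4$. So (D) holds for $L(m)=2^{\lceil\beta m\rceil}$, by Proposition 6 or 7.

Apply Proposition 5 with $M=n^\epsilon\sqrt L$. Use Lemma 4 with $\epsilon/2$, and let $A_j^*$ be the maximum of $|A_\ell|$ on block $j$. Outside the exceptional event, $|X_j|>M$ forces $A_j^*>\sqrt L$ and $|X_j|\le Cn^{\epsilon/2}A_j^*$. Since $L^{p/2}\ge n$,
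$$\sum_j\mathbb E\big[|X_j|^21_{|X_j|>M}\big]\le1+Cn^\epsilon\sum_{\ell<4n}\mathbb E\big[|A_\ell|^21_{|A_\ell|>\sqrt L}\big]\le1+Cn^{1+\epsilon}L^{1-p/2}\le CM^2.$$
Thus $\delta_m\le Cn^{3\epsilon}\sqrt L$.

Choose i.i.d. standard Gaussian vectors $B_\ell$ whose block sums are the $G_j$. By (3), the complete blocks of the windows up to $m$ contribute $\lesssim n^{3\epsilon}\sqrt L$ to $\mathbb E\Delta_n$. There remain at most $m$ spacers and one incomplete block. By Lemma 4 and Gaussian tail bounds, they contribute $\lesssim n^\epsilon(\sqrt L+n^{1/p})$.

For small $\epsilon$ we obtain $\mathbb E\Delta_n=O(n^{\lambda'})$ with $\lambda'<\lambda$. Markov's inequality and Borel–Cantelli along $n=2^m$ give $\Delta_n=o(n^\lambda)$ almost surely.

**Theorem 2(b).** Let $L(m)$ be the least power of two that is at least $m^2$. Take $M=CL$, so that $|X_j|\le M$. Propositions 6 and 5 apply, because the covariance error is bounded under (SG). They give $\delta_m\lesssim1$. Spacers and incomplete blocks also contribute $\lesssim1$, so $\mathbb E\Delta_n\lesssim1$. Borel–Cantelli along $n=2^m$ gives the almost sure bound, with a larger power of $\log n$. ∎

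## 7. Proof of Theorem 3

We correlate the total sum modulo $2\pi q$ with a parity of many macroscopic signs. A gap of about $q^2\log^2q$ sites destroys this correlation, and a step function with few jumps cannot detect it. It nevertheless survives perturbations of the path of size $o(q)$.

**One window.** For a large integer $q$, put
$$w=\lceil q^2\log^2q\rceil,\qquad h=q^2w^2\lceil\log q\rceil,\qquad n=2wh=q^{8+o(1)}.$$
Divide $\{1,\dots,n\}$ into $w$ *cells* of length $2h$. Divide each half of a cell into *pieces* of length $w$. For $x\in\mathbb R^n$, let $S$ be the total sum, $S_v$ the sum over cell $v$, and $D_v$ the difference of the sums over its two halves. Put
$$F(x)=\cos(S/q)\prod_{v=1}^w\operatorname{sign}D_v.$$

With $V$ one-dimensional, let $\psi(y)=\mathbb E\operatorname{sign}\sin(\pi(y+2qV)/n)$. This is an odd trigonometric polynomial bounded by $1$. It has at most $n$ terms, with frequencies in $[-1/(2q),1/(2q)]$.

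Thus $e^{iS_v/q}\psi(D_v)$ is a sum of at most $n$ terms $c\prod_je^{it_jy_j}$. Here $|c|\le1$, the $y_j$ are the sums over the pieces of the cell, and $1/(2q)\le t_j\le3/(2q)$. Replace each factor $e^{it_jy_j}$ by $e^{it_jy_j}-(\cos t_j)^w$, and call the result $u_v$.

On $\{\pm1\}^n$, the function $\Gamma=\operatorname{Re}\prod_vu_v$ has three properties.

1. Uniformly, $\Gamma=\cos(S/q)\prod_v\psi(D_v)+o(1)$, because $(\cos t_j)^w\le e^{-w/(8q^2)}$ is negligible.
2. Averaging $\Gamma$ over the coordinates of any one piece gives zero.
3. Exchanging the halves of any one cell changes the sign of $\Gamma$, because $\psi$ is odd.

Let $\mathbb P_0$ be the uniform law on $\{\pm1\}^n$. Then $\mathbb P_q=(1+\Gamma/2)\mathbb P_0$ is a probability measure.

Under $\mathbb P_0$, the atoms of $D_v$ have mass $O(h^{-1/2})$, and $|D_v|\le n/2$. Therefore
$$\mathbb E_0|\psi(D_v)-\operatorname{sign}D_v|\le2\mathbb P(|D_v|\le2q|V|)+2\mathbb P(2q|V|\ge n/2)\le Cq/\sqrt h=o(1/w).$$
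So $\mathbb E_0|\Gamma-F|\to0$. Since $\mathbb E_0F=0$ and $\mathbb E_0F^2\to1/2$,
$$\mathbb E_qF\to1/4.\tag{20}$$

**The process.** Choose a rapidly increasing sequence of large integers $q_i$, with corresponding parameters $w_i,n_i$. Give the windows $[n_i,2n_i)$ the laws $\mathbb P_{q_i}$, independently. Put independent symmetric signs at all other sites.

To check (H), let $t^-$ and $t^+$ be the step functions on the two sides of a gap of length $k$, using $r$ intervals in total. Suppose $k\ge2(r+2)$. The characteristic functions at $t^-$, $t^+$ and $t^-+t^+$ factor over windows. Only a window that meets both supports can spoil their factorization, and such a window contains the gap.

- If $w_i>r+2$, all three step functions are constant on some cell. By property 3, $\Gamma$ contributes zero to all three characteristic functions.
- If $w_i\le r+2$, the gap contains a whole piece. By property 2, $\Gamma$ again contributes zero.

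Hence the covariance in (H) vanishes when $k\ge2(r+2)$. For smaller $k$, it is at most $2\le2e^{2(r+2)}e^{-k}$. This proves (H).

Property 3 also shows that the variables are symmetric and pairwise independent. So (V) holds with $\Sigma=1$.

**No small exponent.** Suppose an ASIP holds with $\lambda<1/8$. Its variance is $1$, by the central limit theorem that follows from Theorem 1.

On window $i$, the quantities $S$ and $D_v$ computed from $A$ and from $B$ differ by $o(q_i)$ almost surely, uniformly in $v$. Moreover,
$$\mathbb P\big(\min_v|D_v(B)|\le q_i\big)\le Cw_iq_i/\sqrt{h_i}\to0.$$
Thus $F(A)-F(B)\to0$ in probability. But $|F|\le1$, and $\mathbb EF(B)=0$ by symmetry. This contradicts (20). ∎
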